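\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[most]{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{observation}{Observation}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\mdh}{\mathbf{mod}_{\cH}}
\newcommand{\edh}{\mathbf{ed}_{\cH}}
\newcommand{\twh}{\mathbf{tw}_{\cH}}
\newcommand{\had}{\mathbf{had}}
\newcommand{\cpack}{\textup{\textsc{Cycle Packing}}}
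\newcommand{\fpack}{\textup{\textsc{$\cF$-Minor Packing}}}
\newcommand{\mpack}{\textup{\textsc{$\cM$-Packing}}}

\title{Nearly Tight Approximations for Packing Cycles and Planar Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Erd\H{o}s--P\'osa theorem gives an $\Oh(\log n)$-approximation for packing vertex-disjoint cycles, and the same ratio is known for packing models of any fixed planar graph. For cycles, Friggstad and Salavatipour [ISAAC 2007] showed that ratio $\log^{1/2-\epsilon}n$ is quasi-NP-hard. We close this quadratic gap by showing that the correct exponent is $1/2$.

Our main result is an algorithmic meta-theorem. Let $\cM$ be a family of connected graphs that is definable in Counting Monadic Second Order Logic, and suppose that every graph of large treewidth has a subgraph in $\cM$. Then packing vertex-disjoint subgraphs from $\cM$ admits a deterministic polynomial-time $\Oh(\sqrt{\log h})$-approximation, where $h$ is the order of a largest clique minor of the input. The running time does not depend on $h$. The ratio is therefore $\Oh(\sqrt{\log\OPT})$ on all graphs. It is also $\Oh(\sqrt{\log p})$, where $p$ is the modulator size,  the elimination distance or the $\cH$-treewidth with respect to any minor-free family $\cH$.

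We also extend the hardness from cycles to every finite family $\cF$ of connected minors that contains no tree. Together with the known constant-factor approximation in the presence of a tree, this determines the approximability of \fpack{}, up to a factor $\log^{\epsilon}n$, for every finite family of connected graphs that contains a planar graph.
\end{abstract}

\section{Introduction}

In the \fpack{} problem, we are given a graph $G$ and look for as many vertex-disjoint subgraphs as possible, each containing some graph of a fixed family $\cF$ as a minor. The best known special case is \cpack{}, where $\cF=\{K_3\}$. Inamdar, Kanesh, Kundu, Ramanujan and Saurabh~\cite{IKKRS} study such problems on graphs that are close to a well-understood family $\cH$. They measure closeness by the size of a modulator to $\cH$ ($\mdh$), the elimination distance to $\cH$ ($\edh$), and the $\cH$-treewidth ($\twh$). They show that FPT approximation schemes transfer between these parameters, and they obtain such a scheme for \cpack{} when $\cH$ excludes an apex graph as a minor.

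The running time of these schemes is at least exponential in the parameter. If we insist on polynomial time, then the parameter has to appear in the approximation ratio instead, as in the work of Demaine et al.~\cite{Demaine}. In this regime the correct ratio was not known even for \cpack{}, with or without a parameter.

The known polynomial-time algorithms rest on the Erd\H{o}s--P\'osa property~\cite{EP,RS}. They find $k$ disjoint objects together with a set of $f(k)$ vertices that meets all objects, which proves the ratio $f(k)/k$. Salavatipour and Verstra\"ete~\cite{SV} obtained ratio $\Oh(\log n)$ for \cpack{}. For a fixed planar minor, the work of Chekuri and Chuzhoy~\cite{CC} gave a polylogarithmic bound on $f(k)/k$. Chatzidimitriou et al.~\cite{CRST} obtained ratio $\Oh(\log\OPT)$ for the graphs $\theta_r$, and Cames van Batenburg, Huynh, Joret and Raymond~\cite{CHJR} obtained it for every planar graph. This approach cannot go further, because $f(k)=\Omega(k\log k)$ already for cycles.

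On the other side, Friggstad and Salavatipour~\cite{FS} proved that \cpack{} is quasi-NP-hard to approximate within $\log^{1/2-\epsilon}n$. Their bound is nearly tight for \emph{edge}-disjoint cycles, where a greedy algorithm has ratio $\Oh(\sqrt{\log n})$~\cite{KNSVY}. The analysis of that algorithm counts edges, and it fails for vertex-disjoint cycles, since deleting one vertex may delete many edges. To our knowledge, no $o(\log n)$-approximation was known for the vertex-disjoint problem. This leaves two questions.

\begin{tcolorbox}[colback=white,colframe=gray!75!black]
\begin{description}
\item[Question 1:] What is the best ratio achievable in polynomial time for packing cycles and, more generally, planar minors?
\item[Question 2:] How does this ratio depend on $\mdh$, $\edh$ and $\twh$?
\end{description}
\end{tcolorbox}

\subsection{Our contributions}

We answer both questions up to lower-order factors. Call a family $\cM$ of graphs \emph{admissible} if its graphs are connected, it is definable in Counting Monadic Second Order Logic (CMSO), and the graphs with no subgraph in $\cM$ have bounded treewidth. The \mpack{} problem asks for a largest collection of vertex-disjoint subgraphs that belong to $\cM$. The \emph{Hadwiger number} $\had(G)$ is the largest $h$ such that $K_h$ is a minor of $G$.

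\begin{theorem}\label{thm:main}
For every admissible family $\cM$, there is a deterministic polynomial-time algorithm for \mpack{} whose approximation ratio on every graph $G$ is $\Oh\bigl(\sqrt{\log(\had(G)+2)}\bigr)$.
\end{theorem}

The algorithm receives only $G$, and its running time is bounded by a single polynomial for all inputs. Theorem~\ref{thm:main} covers \fpack{} for every finite family $\cF$ of connected graphs containing a planar graph. It also covers cycles of length at least $\ell$, and cycles of length divisible by $\ell$, for fixed $\ell$. For all of these problems the ratio is $\Oh(\sqrt{\log(\OPT+2)})$ on general graphs. It is $\Oh(\sqrt{\log(\twh(G)+2)})$ whenever $\cH$ excludes a fixed minor, and hence the same bound holds with $\edh$ or $\mdh$ in place of $\twh$. In Theorem~\ref{thm:lifting} we extend this to an arbitrary family $\cH$ on which the problem can be approximated.

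Our second result shows that the exponent $1/2$ cannot be improved for any family of connected minors that all contain cycles.

\begin{theorem}\label{thm:hard}
Let $\cF$ be a non-empty finite family of connected graphs, none of which is a tree, and let $\epsilon>0$. Unless $\mathsf{NP}\subseteq\mathsf{ZPTIME}(n^{\mathrm{polylog}\,n})$, there is no polynomial-time $\Oh(\log^{1/2-\epsilon}n)$-approximation for \fpack{}.
\end{theorem}

If $\cF$ contains a tree, then a constant-factor approximation is known from the work of Fiorini, Joret and Wood~\cite{FJW}. We thus arrive at the following classification.

\begin{tcolorbox}[colback=white,colframe=gray!75!black]
Let $\cF$ be a finite family of connected graphs that contains a planar graph. If $\cF$ contains a tree, then \fpack{} has a constant-factor approximation. Otherwise, it has an $\Oh(\sqrt{\log n})$-approximation, and ratio $\log^{1/2-\epsilon}n$ is quasi-NP-hard for every $\epsilon>0$.
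\end{tcolorbox}

All the parameters above are at most $n$, so the exponent $1/2$ is also optimal in Question~2. Along the way we prove a combinatorial statement: for every admissible family, the fractional packing number is $\Oh(\nu\sqrt{\log(\nu+1)})$, where $\nu$ is the packing number (Theorem~\ref{thm:gap}).

\subsection{Our techniques}

We describe the idea for cycles. The Erd\H{o}s--P\'osa algorithm returns $k$ disjoint cycles and a feedback vertex set $S$ of size $\Oh(k\log k)$. Earlier algorithms use $S$ only as an upper bound on $\OPT$. We use it to describe the shape of an optimal solution. Let $g=\sqrt{\log k}$. In any packing, at most $|S|/g=\Oh(gk)$ cycles contain more than $g$ vertices of $S$, and the $k$ cycles that we already have pay for these. Every other cycle consists of at most $g$ vertices of $S$ and at most $g$ paths of the forest $G-S$. A fractional packing of such objects can be rounded with a loss of $\Oh(g)$. The rounding is the averaging argument used for multiple intervals and subtrees by Alon~\cite{Alon} and by Bar-Yehuda et al.~\cite{BHNSS}. Balancing two cases at a threshold $\sqrt{\log n}$ also appears in~\cite{KNSVY}, where the threshold is on the length of a cycle. In our case the cycles may be arbitrarily long.

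For a general family $\cM$, the main difficulty is to compute the fractional packing. The separation problem asks for a lightest subgraph in $\cM$, and we do not know how to solve it in general graphs. Guessing the $g$ vertices that the subgraph uses in $S$ would take time $|S|^{g}$, which is not polynomial. We resolve this by a win-win argument. If $S$ is densely interconnected through $G-S$, then we find a subdivided clique that meets only $\Oh(g)$ members of any packing, and we take it. Otherwise, after discarding a few vertices, each vertex of $S$ is linked to only $2^{\Oh(g)}$ others. There are then only $2^{\Oh(g^2)}=k^{\Oh(1)}$ sets to guess. To replace $\OPT$ by the Hadwiger number, we first split the graph along small separators.

For Theorem~\ref{thm:hard}, we start from a hard instance of \cpack{} and replace its edges by gadgets. A model of a graph in $\cF$ may need several cycles joined in the shape of a tree. We therefore take polynomially many copies of the instance and connect them so that every new cycle has logarithmic length. There is room for only few such cycles, so they change the optimum by at most a constant factor.

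\section{Preliminaries}\label{sec:prelims}

Graphs are finite and simple, connected graphs are non-empty, and logarithms are to base two. Disjoint always means vertex-disjoint. A vertex set is \emph{connected} if it induces a connected graph, and $N(X)$ is the set of vertices outside $X$ that have a neighbor in $X$. A $\rho$-approximation returns a solution of size at least $\OPT/\rho$.

\smallskip\noindent\textbf{Packing problems.}
An \emph{$\cM$-subgraph} of $G$ is a subgraph isomorphic to a graph in $\cM$. It is \emph{minimal} if it has no proper $\cM$-subgraph. A \emph{packing} is a set of disjoint $\cM$-subgraphs, and $\nu(G)$ is the largest size of a packing. A \emph{hitting set} is a set $S\subseteq V(G)$ that meets every $\cM$-subgraph.

\begin{definition}
A family $\cM$ of connected graphs is \emph{admissible} if it is CMSO-definable and there is an integer $\eta\ge1$ such that every graph without an $\cM$-subgraph has treewidth at most $\eta$.
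\end{definition}

If $\cF$ is a finite family of connected graphs containing a planar graph, then the connected graphs with a minor in $\cF$ form an admissible family, by the grid theorem~\cite{RS}. The cycles of length divisible by $\ell$ form an admissible family by a theorem of Thomassen~\cite{Thomassen}.

Until the end of Section~\ref{sec:params}, we fix an admissible family $\cM$ and set $t=\eta+2$. The constants in the $\Oh$-notation depend only on $\cM$. Every graph with a $K_t$ minor has an $\cM$-subgraph. Every minimal $\cM$-subgraph has treewidth at most $\eta+1$, since deleting one of its vertices leaves no $\cM$-subgraph.

We can find an $\cM$-subgraph in polynomial time if one exists. We delete vertices one at a time while the treewidth exceeds $\eta+1$~\cite{Bodlaender}, and then apply Courcelle's theorem~\cite{Courcelle,ALS}. If any vertex was deleted, then the remaining graph has treewidth exactly $\eta+1$, so it still has an $\cM$-subgraph. Repeating the search after deleting single vertices and edges gives a minimal one.

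\smallskip\noindent\textbf{Graph decompositions.}
Let $\cH$ be a family of graphs. An \emph{$\cH$-tree decomposition} of $G$ consists of a rooted tree decomposition $(T,\chi)$ and a set $L\subseteq V(G)$ with the following properties. Each vertex of $L$ occurs in exactly one bag, which is a leaf bag, and $G[H_x]\in\cH$ for every leaf $x$, where $H_x=\chi(x)\cap L$. The width is at most $\ell\geq 0$ if every bag has at most $\ell+1$ vertices outside $L$, and $\twh(G)$ is the least possible width. It is a lower bound on $\edh(G)$ and $\mdh(G)$; see~\cite{IKKRS}.

\begin{observation}\label{obs:had}
Every graph $G$ satisfies $\had(G)<t(\nu(G)+1)$. If $G$ has an $\cH$-tree decomposition of width $\ell$, then $\had(G)\le \ell+1+\max_x\had(G[H_x])$.
\end{observation}
\begin{proof}
A model of $K_{t(\nu(G)+1)}$ would contain $\nu(G)+1$ disjoint models of $K_t$. For the second statement, note that the branch sets of a clique model all meet a common bag $\chi(x)$. At most $\ell+1$ of them meet $\chi(x)\setminus L$, and the others lie inside $H_x$.
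\end{proof}

\smallskip\noindent\textbf{Counting Monadic Second Order Logic.}
CMSO allows quantification over vertices, edges, and sets of either, as well as tests of set sizes modulo constants. A \emph{boundaried graph} is a graph in which some vertices carry distinct labels. The graph $P\oplus K$ is obtained from the disjoint union of $P$ and $K$ by identifying equally labeled vertices and merging parallel edges. For a sentence $\psi$, we write $P\equiv_\psi P'$ if $P$ and $P'$ have the same set of labels and, for every $K$, we have $P\oplus K\models\psi$ if and only if $P'\oplus K\models\psi$.

\begin{proposition}[\cite{Courcelle,Meta}]\label{prop:finite}
For every CMSO sentence $\psi$ and every finite set of labels, the relation $\equiv_\psi$ has finitely many classes.
\end{proposition}

For a fixed sentence and a fixed number of labels, finitely many graphs $K$ suffice to tell the classes apart. We hardwire these graphs, and one representative of each class, into the algorithm. Courcelle's theorem then finds the representative of a given boundaried graph of bounded treewidth in polynomial time.

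\smallskip\noindent\textbf{Known results.}
We use the following theorems.

\begin{proposition}[Cames van Batenburg et al.~\cite{CHJR}]\label{prop:ep}
For every planar graph $P$, there are a constant $c$ and a polynomial-time algorithm that, given $G$, finds $k$ disjoint models of $P$ for some $k\geq 0$, together with a set $X$ of at most $ck\log(k+1)$ vertices such that $G-X$ has no $P$ minor.
\end{proposition}

\begin{proposition}[Kostochka and Pyber~\cite{KP}]\label{prop:kp}
Let $g\ge2$. Every graph with $N\ge1$ vertices and at least $4^{t^2}N^{1+1/g}$ edges contains a subdivision of $K_t$ with at most $7gt^2\log t$ vertices.
\end{proposition}

Up to isomorphism, there are $g^{\Oh(1)}$ such subdivisions, and each has treewidth $t-1$. Hence deterministic color coding~\cite{AYZ} finds one in time $2^{\Oh(g)}N^{\Oh(1)}$.

\begin{proposition}[Alon, Seymour and Thomas~\cite{AST}]\label{prop:ast}
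Given an $N$-vertex graph with no $K_{h}$ minor and a vertex set $S$, one can find, in time polynomial in $N$ and $h$, a set of at most $h^{3/2}\sqrt N$ vertices whose deletion leaves at most $\frac23|S|$ vertices of $S$ in each component.
\end{proposition}

We also use the fact that an $N$-vertex graph with no $K_{h}$ minor has $\Oh(h^2N)$ edges~\cite{Kostochka}. The next two lemmas are standard (see~\cite{RS} and~\cite{FLMS}). We include the proofs because we need these particular forms.

\begin{lemma}\label{lem:greedy}
Let $D$ be a graph of treewidth at most a constant $w$. Let $\cC$ be a family of connected vertex sets of $D$ such that, for any $U\subseteq V(D)$, we can find in polynomial time a member of $\cC$ inside $U$ if there is one. Then we can find in polynomial time disjoint sets $C_1,\dots,C_p\in\cC$, for some $p\ge 0$, and a set of at most $(w+1)p$ vertices that meets every member of $\cC$.
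\end{lemma}
\begin{proof}
Take a rooted tree decomposition of width $w$. Choose a deepest node $x$ such that the remaining vertices in the bags at or below $x$ contain a member of $\cC$. Record this member, put the bag of $x$ into the output set, and delete all vertices in the bags at or below $x$. Repeat while possible. By connectivity and the choice of $x$, every member that is destroyed in this step meets the bag of $x$.
\end{proof}

\begin{lemma}\label{lem:closure}
Let $D$ be a graph of treewidth at most a constant $w$, and let $W\subseteq V(D)$. We can find in polynomial time a set $W^+\supseteq W$ of size $\Oh(|W|)$, and a partition of $V(D)\setminus W^+$ into $\Oh(|W|+1)$ parts, such that every part $R$ satisfies $N(R)\subseteq W^+$ and $|N(R)|\le2(w+1)$.
\end{lemma}
\begin{proof}
Take a rooted binary tree decomposition of width $w$. For each vertex of $W$, mark one node whose bag contains it, and close the marked set under lowest common ancestors. At most $2|W|$ nodes are now marked. Deleting them leaves at most $4|W|+1$ subtrees, each adjacent to at most two marked nodes. Let $W^+$ be the union of the marked bags. Each subtree gives one part, consisting of the vertices outside $W^+$ that occur in its bags.
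\end{proof}

\section{Rounding Fractional Packings}\label{sec:rounding}

In this section, we bound the gap between fractional and integral packings. This already gives the algorithm for \cpack{}. A \emph{fractional packing} assigns a number $x_M\ge0$ to each minimal $\cM$-subgraph $M$ of $G$, so that $\sum_{M\ni v}x_M\le1$ for every vertex $v$. Its value is $|x|=\sum_Mx_M$, and an algorithm receives it as the list of its non-zero entries.

We first transfer Proposition~\ref{prop:ep} to the family $\cM$.

\begin{lemma}\label{lem:ep}
Given $G$, we can find in polynomial time a packing of some size $k$, together with a hitting set of size $\Oh(k\log(k+1))$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:ep} with $P$ the $(\eta+1)\times(\eta+1)$ grid. Each model of $P$ has treewidth greater than $\eta$, so it contains an $\cM$-subgraph. The graph $G-X$ has bounded treewidth by the grid theorem, so we can apply Lemma~\ref{lem:greedy} to the vertex sets of its $\cM$-subgraphs. We return the larger of the two packings and the union of the two vertex sets.
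\end{proof}

Deleting $q\geq 1$ vertices from a cycle leaves at most $q$ paths. The following lemma shows that minimal $\cM$-subgraphs behave in the same way, even though their degrees may be unbounded.

\begin{lemma}\label{lem:components}
If $M$ is a minimal $\cM$-subgraph and $\emptyset\ne W\subseteq V(M)$, then $M-W$ has $\Oh(|W|)$ components.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:closure} to $M$ and $W$, with $w=\eta+1$. Each component of $M-W$ contains a vertex of $W^+$ or a component of $M-W^+$. It therefore suffices to show that each part $R$ consists of $\Oh(1)$ components $C_1,\dots,C_p$ of $M-W^+$.

Let $\varphi$ define $\cM$, and let $P_j=M[N(R)\cup C_1\cup\dots\cup C_j]$, with boundary $N(R)$. We have $M=P_j\oplus(M-(C_1\cup\dots\cup C_j))$. If $P_i\equiv_\varphi P_j$ for some $i<j$, then replacing $P_j$ by $P_i$ shows that $M-(C_{i+1}\cup\dots\cup C_j)$ belongs to $\cM$. This contradicts minimality. Hence $p=\Oh(1)$ by Proposition~\ref{prop:finite}.
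\end{proof}

\begin{lemma}\label{lem:round}
Let $S$ be a hitting set of $G$, and let $g\ge1$. Let $x$ be a fractional packing in which every $M$ with $x_M>0$ contains at most $g$ vertices of $S$. Then we can find in polynomial time a packing $\cP$ with $|x|\le\Oh(g)\cdot|\cP|$.
\end{lemma}
\begin{proof}
Fix a rooted tree decomposition of $G-S$ of width $\eta$. For a connected subgraph $C$ of $G-S$, the nodes whose bags meet $C$ form a subtree. Call the bag at the root of this subtree the \emph{top bag} of $C$. If $C$ and $C'$ intersect, then so do their subtrees, and thus the root of one subtree belongs to the other. Hence one of $C,C'$ meets the top bag of the other.

For $M$ in the support of $x$, let $\Gamma(M)$ be the union of $V(M)\cap S$ and the top bags of the components of $M-S$. By Lemma~\ref{lem:components}, there is a number $\gamma=\Oh(g)$ with $|\Gamma(M)|\le\gamma$ for all such $M$. If $M$ and $M'$ intersect, where possibly $M=M'$, then $M'$ meets $\Gamma(M)$ or $M$ meets $\Gamma(M')$. Therefore, every subfamily $\cA$ of the support satisfies
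\[
\sum_{M\in\cA}x_M\sum_{\substack{M'\in\cA\\ M'\text{ meets }M}}x_{M'}
\;\le\;2\sum_{M\in\cA}x_M\sum_{v\in\Gamma(M)}\ \sum_{M'\ni v}x_{M'}
\;\le\;2\gamma\sum_{M\in\cA}x_M .
\]
So if $\cA\neq\emptyset$, then there is an $M\in\cA$ such that the members of $\cA$ meeting $M$ have total value at most $2\gamma$. Starting with the whole support, we repeatedly put such an $M$ into $\cP$ and remove from $\cA$ all members that meet it. In the end, $|x|\le2\gamma|\cP|$.
\end{proof}

\begin{theorem}\label{thm:gap}
Given a graph $G$ and a fractional packing $x$, we can find in polynomial time a packing $\cP$ with $|x|=\Oh\bigl(|\cP|\sqrt{\log(|\cP|+1)}\bigr)$.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:ep} gives a packing of size $k$ and a hitting set $S$. If $k=0$, then $S=\emptyset$ and $|x|=0$. Otherwise, let $g=\lceil\sqrt{\log(k+1)}\rceil$. Since $\sum_Mx_M|V(M)\cap S|\le|S|$, the subgraphs with more than $g$ vertices in $S$ have total value at most $|S|/g=\Oh(gk)$. We apply Lemma~\ref{lem:round} to the remaining subgraphs and let $\cP$ be the larger of the two packings. Then $|x|=\Oh(g|\cP|)$ and $|\cP|\ge k$.
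\end{proof}

For cycles, an optimal fractional packing can be computed by the ellipsoid method~\cite{GLS}, since the dual separation problem is to find a lightest cycle. This gives the following.

\begin{corollary}
\cpack{} admits a polynomial-time $\Oh(\sqrt{\log(\OPT+2)})$-approximation.
\end{corollary}

\section{Packing Problems in General Graphs}\label{sec:general}

We now obtain the same ratio for every admissible family. In Section~\ref{sec:algorithm}, we derive the algorithm from two technical lemmas, which we prove in Section~\ref{sec:technical}.

\subsection{The Algorithm}\label{sec:algorithm}

The first lemma either makes cheap progress, or produces a short list of candidates for the intersection of an $\cM$-subgraph with the hitting set.

\begin{lemma}\label{lem:winwin}
Let $G$ be an $n$-vertex graph, let $g\ge2$ be an integer, and let $S$ be a hitting set with $1\le|S|\le2^{g^2}$. In time $2^{\Oh(g^2)}n^{\Oh(1)}$, we can find one of the following:
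\begin{enumerate}
\item[(a)] an $\cM$-subgraph that meets $\Oh(g)$ members of every packing of $G$;
\item[(b)] a family $\cW$ of $2^{\Oh(g^2)}$ subsets of $S$, each of size at most $2g$, such that in every packing all but at most $|S|/g$ members $M$ satisfy $V(M)\cap S\in\cW$.
\end{enumerate}
\end{lemma}

The second lemma solves the separation problem for one candidate.

\begin{lemma}\label{lem:oracle}
Let $S$ be a hitting set of $G$, let $W\subseteq S$ have size at most $b$, where $b\ge1$, and let $y\colon V(G)\to\mathbb{Q}_{\ge0}$. In time $2^{\Oh(b^2)}$ times a polynomial in the input size, we can find an $\cM$-subgraph of $G-(S\setminus W)$ of least $y$-weight, or conclude that there is none.
\end{lemma}

\begin{theorem}\label{thm:opt}
\mpack{} admits a deterministic polynomial-time $\Oh(\sqrt{\log(\OPT+2)})$-approximation.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:ep} gives a packing $\cP_0$ of size $k$ and a hitting set $S$ with $k\le|S|=\Oh(k\log(k+1))$. We may assume that $k\ge1$. Let $g=\max\{2,\lceil\sqrt{\log|S|}\rceil\}$. Then
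\[
g=\Theta\bigl(\sqrt{\log(k+1)}\bigr),\qquad |S|=\Oh(g^2k),\qquad 2^{\Oh(g^2)}=(n+1)^{\Oh(1)} .
\]

We apply Lemma~\ref{lem:winwin} repeatedly, always with this value of $g$ and with what remains of $S$. Whenever outcome (a) occurs, we add the subgraph to a packing $\cP_1$ and delete its vertices. We stop when outcome (b) occurs, or when no vertex of $S$ remains, in which case we set $\cW=\emptyset$. Let $G'$ be the remaining graph. Each deletion lowers $\nu$ by $\Oh(g)$, so
\begin{equation}\label{eq:first}
\nu(G)\le\nu(G')+\Oh(g)\cdot|\cP_1| .
\end{equation}

Consider the linear program for fractional packings of $G'$, restricted to the minimal $\cM$-subgraphs $M$ such that $V(M)\cap S$ is contained in some $W\in\cW$. By (b), its optimum is at least $\nu(G')-|S|/g$. The dual program asks for non-negative vertex weights under which each of these subgraphs has weight at least one. To separate over the dual, we apply Lemma~\ref{lem:oracle} to each $W\in\cW$ and shrink the lightest subgraph found to a minimal one. Thus the ellipsoid method~\cite{GLS} computes an optimal primal solution in polynomial time. Lemma~\ref{lem:round} turns it into a packing $\cP_2$ of $G'$ with
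\begin{equation}\label{eq:second}
\nu(G')\le|S|/g+\Oh(g)\cdot|\cP_2| .
\end{equation}
By \eqref{eq:first} and \eqref{eq:second}, we have $\nu(G)\le\Oh(g)\cdot(|\cP_0|+|\cP_1|+|\cP_2|)$. We return the larger of the packings $\cP_0$ and $\cP_1\cup\cP_2$. Since $k\le\OPT$, the theorem follows.
\end{proof}

\subsection{Proofs of Technical Lemmas}\label{sec:technical}

We begin with two tools, which we use again in Section~\ref{sec:params}. The first is a version of the marking procedure of Kim et al.~\cite{Kim}.

\begin{lemma}\label{lem:mark}
There is a constant $c_0\geq 1$ with the following property. Given a hitting set $S$ of $G$ and an integer $r\ge2$, we can find in polynomial time
\begin{itemize}
\item disjoint connected sets $R_1,\dots,R_p\subseteq V(G)\setminus S$, each with at least $r$ neighbors in $S$, and
\item a set $Y\supseteq S$ with $|Y\setminus S|\le c_0p$, such that every component of $G-Y$ has at most $r+2t$ neighbors.
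\end{itemize}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:greedy} to $G-S$ and the family of connected sets with at least $r$ neighbors in $S$. To look for such a set inside $U$, it suffices to inspect the components of $G[U]$. We obtain $R_1,\dots,R_p$ and a set $Z_0$ of size at most $(\eta+1)p$. Apply Lemma~\ref{lem:closure} to $G-S$ and $Z_0$, and let $Y=S\cup Z_0^+$. A component of $G-Y$ has fewer than $r$ neighbors in $S$ and at most $2(\eta+1)$ neighbors in $Z_0^+$.
\end{proof}

\begin{definition}[Sketch]
Let $U\subseteq V(G)$, and let $\cC$ be a list of disjoint connected sets of $G-U$. Start with the graph $G[U]$ and process the sets $C\in\cC$ in turn. If $N(C)\cap U$ contains two vertices that are not yet adjacent, add an edge between one such pair and call $C$ \emph{used}. The resulting graph on $U$ is the \emph{sketch} of $(U,\cC)$.
\end{definition}

If $C$ is unused, then $N(C)\cap U$ is a clique of the sketch. Moreover, $G$ contains a subdivision of the sketch, in which each added edge is routed through its own used set.

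\begin{proof}[Proof of Lemma~\ref{lem:winwin}]
Let $s=|S|$, so that $s^{1/g}\le2^g$. Apply Lemma~\ref{lem:mark} with $r=t$, and let $Z=Y\setminus S$. Every component of $G-Y$ has at most $3t$ neighbors.

\begin{claim}\label{cl:cheap}
A subdivision $K$ of $K_t$ in $G$ that has $q$ vertices in $Y$ meets $\Oh(q)$ members of every packing.
\end{claim}
\begin{proof}
We have $q\ge1$, since $K$ contains an $\cM$-subgraph. As $K$ is connected and has maximum degree $t-1$, it meets at most $tq$ components of $G-Y$. An $\cM$-subgraph is connected and meets $S$. So if it meets a component $C$ of $G-Y$, then it contains a vertex of $N(C)$. Hence $K$ meets at most $q+3t^2q$ members of a packing.
\end{proof}

Thus, to reach outcome (a), it suffices to find a subdivision of $K_t$ with $\Oh(g)$ vertices in $Y$. We make two attempts, and we reach outcome (b) if both fail.

\medskip\noindent\textbf{Step 1: bounding the size of $Y$.}
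Suppose that $p\ge2\cdot4^{t^2}2^gs$. The sets $R_i$ are disjoint and $|Z|\le c_0p$, so at least half of them contain at most $2c_0$ vertices of $Z$. Consider the sketch of these sets on $S$. If one of them is unused, then the sketch contains $K_t$. Otherwise, the sketch has at least $4^{t^2}s^{1+1/g}$ edges, and Proposition~\ref{prop:kp} applies. In both cases we find in the sketch a subdivision of $K_t$ with $\Oh(g)$ vertices and edges. Routing its edges in $G$ adds at most $2c_0$ vertices of $Y$ per edge, and we obtain outcome (a).

We may therefore assume that $|Y|=\Oh(2^gs)$. In particular, $|Y|^{1/g}=\Oh(2^g)$.

\medskip\noindent\textbf{Step 2: bounding the number of connections in $Y$.}
Let $A$ be the sketch on $Y$ of the components of $G-Y$. If $A$ has at least $4^{t^2}|Y|^{1+1/g}$ edges, then Proposition~\ref{prop:kp} again gives outcome (a). So assume that $|E(A)|=\Oh(4^gs)$.

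Let $B$ be the graph on $Y$ in which two vertices are adjacent if they are adjacent in $G$, or if both are neighbors of one component of $G-Y$. Every edge of $B$ that is not in $A$ lies in the neighborhood of a used component. There are at most $|E(A)|$ used components, each with at most $3t$ neighbors. Hence $m=|E(B)|=\Oh(4^gs)$.

\medskip\noindent\textbf{Step 3: listing the candidates.}
Let $\Delta=\lceil4tgm/s\rceil+1$, so that $\Delta=2^{\Oh(g)}$. Let $S_1$ be the set of vertices of $S$ that have degree greater than $\Delta$ in $B$. Then $|S_1|\le2m/\Delta$.

Define the \emph{load} of a set $C\subseteq V(G)\setminus S$ as $\sum_{z\in C\cap Z}\deg_B(z)$. At most $2m/\Delta$ disjoint sets have load greater than $\Delta$. So Lemma~\ref{lem:greedy} gives a set $Z_1$ of size at most $(\eta+1)\cdot2m/\Delta$ such that every component of $G-S-Z_1$ has load at most $\Delta$. Altogether,
\[
|S_1\cup Z_1|\le\frac{2tm}{\Delta}\le\frac{s}{2g}.
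\]

Let $B'$ be the graph on $S\setminus S_1$ in which $u$ and $v$ are adjacent if $G$ has a $u$--$v$ path whose inner vertices all avoid $S\cup Z_1$. We claim that $B'$ has maximum degree at most $\Delta^2$. Fix $u$ and consider such a path to a vertex $v$. If the path avoids $Z$, then $v$ is a neighbor of $u$ in $B$. Otherwise, let $z$ and $z'$ be its first and last vertices in $Z$. Then $uz$ and $z'v$ are edges of $B$, and $z,z'$ lie in the same component of $G-S-Z_1$. This component has load at most $\Delta$, so each $z$ accounts for at most $\Delta$ choices of $v$. Since $\deg_B(u)\le\Delta$, the claim follows.

Let $\cW$ be the family of connected vertex sets of $B'$ of size at most $2g$. Each such set is the vertex set of a walk of length at most $4g$. Hence $|\cW|\le s(\Delta^2+1)^{4g}=2^{\Oh(g^2)}$, and $\cW$ can be listed within the stated time.

Finally, consider any packing. At most $s/(2g)$ of its members meet $S_1\cup Z_1$, and at most $s/(2g)$ of them contain more than $2g$ vertices of $S$. Every other member $M$ is connected, meets $S$, and avoids $S_1\cup Z_1$. So $V(M)\cap S$ is connected in $B'$, and it belongs to $\cW$. This is outcome (b).
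\end{proof}

For Lemma~\ref{lem:oracle}, we cannot apply Courcelle's theorem directly, because the graph may have treewidth about $b$. We use the fact that the \emph{solution} has bounded treewidth, so that partial solutions have equivalents of size $\Oh(b)$. Dynamic programming over representatives of linear size was used in a similar way by Baste, Sau and Thilikos~\cite{BST}.

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
Let $\psi$ be a CMSO sentence stating that a graph belongs to $\cM$ and has treewidth at most $\eta+1$. The second condition can be expressed by excluding finitely many minors. The weights are non-negative, so some lightest $\cM$-subgraph is minimal and satisfies $\psi$.

\begin{claim}\label{cl:key}
Given a boundaried graph $P$ of treewidth at most $\eta+1$ with $\Oh(b)$ boundary vertices, we can compute in polynomial time a boundaried graph $\mathsf{key}(P)\equiv_\psi P$ with $\Oh(b)$ vertices.
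\end{claim}
\begin{proof}
Apply Lemma~\ref{lem:closure} to $P$ and its boundary. For each part $R$, consider the graph on $R\cup N(R)$ formed by the edges that have an end in $R$, with boundary $N(R)$. Replace it by its representative under $\equiv_\psi$, which has $\Oh(1)$ vertices by Proposition~\ref{prop:finite}. For every $K$, the graph $P\oplus K$ is obtained by gluing this piece to the rest along $N(R)$. So each replacement preserves the class of $P$. There are $\Oh(b)$ parts and $\Oh(b)$ vertices outside them.
\end{proof}

Let $D=G-(S\setminus W)$. Take a rooted binary tree decomposition of $G-S$ of width $\eta$, add $W$ to every bag, and add a new root with an empty bag. This gives a tree decomposition $(T,\beta)$ of $D$ with bags of size $\Oh(b)$. Let $V_x$ be the union of the bags at or below a node $x$. We view each subgraph $P$ of $D[V_x]$ as a boundaried graph with boundary $V(P)\cap\beta(x)$, where each boundary vertex is labeled by its own name.

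We compute a table of such subgraphs for each node, from the leaves up. A \emph{candidate} at $x$ is the union of one subgraph of $D[\beta(x)]$ and one table entry from each child of $x$. We discard the candidates of treewidth greater than $\eta+1$, and we keep a lightest candidate for each value of $\mathsf{key}$. There are $2^{\Oh(b^2)}$ possible keys and $2^{\Oh(b^2)}$ subgraphs of a bag, so the running time is as claimed.

Call a subgraph $P$ of $D[V_x]$ \emph{extendable} if $P\oplus K\models\psi$ for some $K$. We show by induction that, for every extendable $P$, the table of $x$ has an entry that is equivalent to $P$ and no heavier. Write $P$ as the union of its restriction $P_0$ to $\beta(x)$ and its restrictions $P_i$ to the sets $V_{x_i}$, where $x_i$ ranges over the children of $x$. Each $P_i$ is attached to the rest of $P\oplus K$ only through $\beta(x_i)$, so it is extendable. We replace the graphs $P_i$, one at a time, by the entries given by induction. An entry has the same boundary as $P_i$, and its other vertices lie in $V_{x_i}\setminus\beta(x_i)$. The result is therefore a candidate $P'\equiv_\psi P$ that is no heavier than $P$. Since $P'\oplus K\models\psi$, the treewidth of $P'$ is at most $\eta+1$, and $P'$ is not discarded. The entry kept for $\mathsf{key}(P')$ has the required properties.

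Consequently, a lightest entry of the root table that satisfies $\psi$ is a lightest $\cM$-subgraph of $D$. If no entry satisfies $\psi$, then $D$ has no $\cM$-subgraph.
\end{proof}

\section{Approximation Ratios in Terms of Structural Parameters}\label{sec:params}

In Section~\ref{sec:had}, we prove Theorem~\ref{thm:main}. By Observation~\ref{obs:had}, it implies the bounds in terms of $\mdh$, $\edh$ and $\twh$ for every minor-free family $\cH$. In Section~\ref{sec:lifting}, we treat arbitrary families $\cH$.

\subsection{The Hadwiger Number}\label{sec:had}

We split the graph recursively along separators, as in the approximation schemes of Fomin, Lokshtanov and Saurabh~\cite{FLS}. The difference is that all bounds here must be polynomial in the Hadwiger number.

\begin{lemma}\label{lem:separator}
Let $h\ge2$, let $\had(G)\le h$, and let $S$ be a non-empty hitting set of $G$. In time polynomial in $|V(G)|$ and $h$, we can find a set $X$ of size $\Oh(h^5\sqrt{|S|})$ such that every component of $G-X$ contains at most $\frac23|S|$ vertices of $S$.
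\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:mark} with $r=h+1$. The sketch of $R_1,\dots,R_p$ on $S$ is a minor of $G$. So it has no clique on $h+1$ vertices, and it has $\Oh(h^2|S|)$ edges. Hence every $R_i$ is used, $p=\Oh(h^2|S|)$, and $|Y|=\Oh(h^2|S|)$.

Now consider the sketch on $Y$ of the components of $G-Y$. It has $\Oh(h^2|Y|)$ edges, so $\Oh(h^4|S|)$ components are used. Let $G^*$ be obtained from $G$ by contracting each used component to a single vertex and deleting the unused components. Then $G^*$ is a minor of $G$ with $\Oh(h^4|S|)$ vertices. Proposition~\ref{prop:ast}, applied to $G^*$ and $S$, gives a set $X^*$ of size $\Oh(h^{7/2}\sqrt{|S|})$. Let $X$ consist of $X^*\cap Y$ and of the sets $N(C)$ for all components $C$ whose contracted vertex is in $X^*$. Each $N(C)$ has size $\Oh(h)$, so $X$ has the stated size.

Let $u$ and $v$ be consecutive vertices of $Y$ on a path in $G-X$. If the path passes between them through an unused component, then $uv$ is an edge of the sketch. So in every case, $u$ and $v$ are adjacent in $G$ or both are neighbors of a used component. The vertex of such a component is not in $X^*$, because $u\notin X$. Hence vertices of $S$ that are connected in $G-X$ are also connected in $G^*-X^*$, and the lemma follows.
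\end{proof}

\begin{lemma}\label{lem:shatter}
Under the assumptions of Lemma~\ref{lem:separator}, we can find in polynomial time a set $Z$ with $|Z|\le|S|/(4h)$ such that every component of $G-Z$ contains $\Oh(h^{12})$ vertices of $S$.
\end{lemma}
\begin{proof}
Let $r=ch^{12}$ for a sufficiently large constant $c$. While some component $D$ contains $s'>r$ vertices of $S$, we apply Lemma~\ref{lem:separator} to $D$ and $S\cap V(D)$, and move the resulting set into $Z$. We charge $\Oh(h^5/\sqrt{s'})$ to each vertex of $S\cap V(D)$. For a fixed vertex, the successive values of $s'$ exceed $r$, and each is at most $2/3$ of the previous one. Its total charge is therefore $\Oh(h^5/\sqrt r)$, which is at most $1/(4h)$ by the choice of $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that we know $h=\max\{2,\had(G)\}$. We maintain a hitting set $S$, which is initially $V(G)$. If $S$ becomes empty, then $\nu(G)=0$ and we stop.

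In one round, we compute $Z$ by Lemma~\ref{lem:shatter}. Every component $D$ of $G-Z$ satisfies $\nu(D)=\Oh(h^{12})$. We apply Lemma~\ref{lem:ep} to each $D$, and obtain a packing $\cP_D$ and a hitting set $S_D$ of $D$. Let $k=\sum_D|\cP_D|$. Then $\sum_D|S_D|=\Oh(k\log h)$. The set $S'=Z\cup\bigcup_DS_D$ is a hitting set of $G$, because $\cM$-subgraphs are connected. If $|S'|<|S|/2$, we replace $S$ by $S'$ and begin a new round. There are $\Oh(\log n)$ rounds.

In the last round, we have $|S|/2\le|S'|\le|S|/4+\Oh(k\log h)$. Hence $|S|=\Oh(k\log h)$, and $|Z|\le|S|/(4h)=\Oh(k)$. We now run the algorithm of Theorem~\ref{thm:opt} on each component $D$, and we let $k'$ be the total size of the resulting packings. Since $\nu(D)=\Oh(h^{12})$, we get
\[
\nu(G)\le|Z|+\sum_D\nu(D)\le\Oh(k)+\Oh\bigl(\sqrt{\log h}\bigr)\cdot k' .
\]
The larger of the two packings, of sizes $k$ and $k'$, achieves the claimed ratio.

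As $h$ is not known, we try all values from $2$ to $\max\{2,n\}$. We abandon a run if it fails or exceeds the polynomial time bound, and we return the largest valid packing found.
\end{proof}

\subsection{Arbitrary Base Families}\label{sec:lifting}

We now combine Theorem~\ref{thm:main} with the ``bucket versus ocean'' argument of Inamdar et al.~\cite{IKKRS}. The result lifts an approximation algorithm from any family $\cH$ to all graphs, without any dependence of the running time on the width.

\begin{theorem}\label{thm:lifting}
Let $\cH$ be a family of graphs on which \mpack{} admits a polynomial-time $\alpha$-approximation. Given a graph with an $\cH$-tree decomposition of width $\ell$, we can approximate \mpack{} in polynomial time within the ratio
\[
\max\Bigl\{\alpha+1,\ \Oh\bigl(\sqrt{\log(\alpha(\ell+2))}\bigr)\Bigr\}.
\]
\end{theorem}
\begin{proof}
For each leaf $x$, run the $\alpha$-approximation on $G[H_x]$, and let $k_x$ be the size of its packing. Call $x$ \emph{good} if $k_x\ge\ell+1$. Let $G'$ be obtained from $G$ by deleting the bags of all good leaves. An $\cM$-subgraph that meets the bag of a good leaf $x$ either lies inside $H_x$, or contains one of the at most $\ell+1\le k_x$ other vertices of that bag. Hence
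\[
\nu(G)\le\nu(G')+(\alpha+1)\sum_{x\text{ good}}k_x .
\]
Every other leaf satisfies $\nu(G[H_x])\le\alpha\ell$. Both parts of Observation~\ref{obs:had}, applied to the decomposition restricted to $G'$, give $\had(G')\le\ell+1+t(\alpha\ell+1)$. We apply Theorem~\ref{thm:main} to $G'$ and add the packings of the good leaves.
\end{proof}

\section{Hardness of Approximation}\label{sec:hard}

In this section, we prove Theorem~\ref{thm:hard}. Constants now depend only on $\cF$. An \emph{$\cF$-model} is a subgraph that has a minor in $\cF$, and $\nu_\circ(G)$ is the largest number of disjoint cycles in $G$. We start from the following result. The degree bound holds because the reduction in~\cite{FS} produces graphs of maximum degree three.

\begin{proposition}[Friggstad and Salavatipour~\cite{FS}]\label{prop:fs}
Let $\epsilon>0$. Unless $\mathsf{NP}\subseteq\mathsf{ZPTIME}(n^{\mathrm{polylog}\,n})$, there is no polynomial-time $\Oh(\log^{1/2-\epsilon}n)$-approximation for \cpack{} on graphs of maximum degree three.
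\end{proposition}

\subsection{The Construction}

\noindent\textbf{The gadget.}
For a graph $Q$, let $\cB(Q)$ be the family of graphs in which every block is isomorphic to a subgraph of $Q$. Choose a connected graph $Q$ with as few edges as possible such that some graph $K\in\cB(Q)$ has a minor in $\cF$. Such a $Q$ exists, since every member of $\cF$ is a candidate. We may take $K$ to be connected.

Every graph in $\cF$ has a cycle, so $Q$ is not a tree. Let $e$ be an edge on a cycle of $Q$, let $J=Q-e$, and call the ends of $e$ the \emph{terminals} of $J$. The graph $J$ is connected and has fewer edges than $Q$. Therefore,
\begin{equation}\label{eq:J}
\text{no graph in $\cB(J)$ has a minor in $\cF$.}
\end{equation}

Let $\Theta$ be the tree whose nodes are the vertices and the blocks of $K$, where each vertex is adjacent to the blocks that contain it. Fix an embedding of each block $B$ into $Q$, and label the edge $aB$ of $\Theta$ by the image of $a$ in $V(Q)$. Let $\theta=|V(\Theta)|$.

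\smallskip\noindent\textbf{Preprocessing.}
Let $G$ be an instance of \cpack{} of maximum degree three. We exhaustively delete vertices of degree at most one, and suppress vertices of degree two whose neighbors are non-adjacent. This preserves $\nu_\circ$, and packings lift back to the original graph. We may assume that the resulting graph, still called $G$, has $n\ge3$ vertices. Lemma~\ref{lem:ep} gives $k_0$ disjoint cycles and a feedback vertex set $S$ of size $\Oh(k_0\log n)$.

Since $G-S$ is a forest, we have $|E(G)|\le n+3|S|$. Hence the number of vertices of degree three is $2(|E(G)|-n)\le6|S|$. Every vertex of degree two lies in a triangle, and thus in $S\cup N(S)$. So $n\le10|S|$, which gives
\begin{equation}\label{eq:k0}
n/\log n=\Oh(k_0).
\end{equation}

\smallskip\noindent\textbf{The instance.}
Let $G_1$ be obtained from $G$ by replacing each edge $uv$ with its own copy of $J$, whose terminals are identified with $u$ and $v$. We call these copies \emph{gadgets}. Set
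\[
\lambda=\lceil\log n\rceil,\qquad d=3|V(Q)|+\theta,\qquad N=2|V(Q)|\cdot d^{\lambda+1}\cdot(\theta|V(Q)|)^{\theta+1}.
\]
Note that $N=n^{\Oh(1)}$. Take $N$ disjoint copies of $G_1$, on the vertex set $V(G_1)\times[N]$. We call $\{v\}\times[N]$ the \emph{fiber} of $v$.

We add \emph{fiber edges} by a greedy rule, in the spirit of the high-girth construction of Erd\H{o}s and Sachs~\cite{ES}. Call a vertex \emph{saturated} if it is incident to $\theta$ fiber edges. While some fiber contains two unsaturated vertices at distance greater than $\lambda$ in the current graph, we join them by a fiber edge. Let $G_2$ be the final graph. It is computed in polynomial time, and its maximum degree is at most $d$.

\begin{observation}\label{obs:fiber}
Every cycle of $G_2$ that contains a fiber edge has more than $\lambda$ vertices. Every fiber has at most $d^{\lambda+1}$ unsaturated vertices.
\end{observation}
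\begin{proof}
For the first statement, consider the fiber edge of the cycle that was added last. For the second, note that the unsaturated vertices of a fiber are pairwise at distance at most $\lambda$.
\end{proof}

\subsection{Analysis of the Reduction}

\begin{lemma}\label{lem:complete}
The graph $G_2$ contains $\Omega(N\cdot\nu_\circ(G))$ disjoint $\cF$-models.
\end{lemma}
\begin{proof}
Let $C$ be a cycle of $G$. Take the gadget of one edge of $C$, and join its terminals by a path through the gadgets of the other edges of $C$. This gives a subdivision $Q_C$ of $Q$ in $G_1$. For $u\in V(Q)$, let $v_u$ be the corresponding vertex of $Q_C$. Disjoint cycles give disjoint subdivisions. It therefore suffices to find $\Omega(N)$ disjoint models of $K$ inside $V(Q_C)\times[N]$.

Define an edge-labeled multigraph $\Lambda$ on $[N]$. It has an edge $ij$ with label $u$ whenever $(v_u,i)(v_u,j)$ is a fiber edge. Its maximum degree is at most $\theta|V(Q)|$. Call an index $i$ \emph{full} if $(v_u,i)$ is saturated for every $u\in V(Q)$. A full index has $\theta$ distinct neighbors along edges of each label. By Observation~\ref{obs:fiber}, at most $|V(Q)|d^{\lambda+1}$ indices are not full. By the choice of $N$, there are at least $N/2$ indices whose ball of radius $\theta$ in $\Lambda$ consists of full indices. Since $\Lambda$ has bounded degree, we can select $\Omega(N)$ of them with pairwise disjoint balls.

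In each selected ball, we embed $\Theta$ injectively and with the correct labels. We start at the center and add one node at a time, each adjacent to a node already placed. This is always possible, because $\theta$ neighbors with the required label are available and fewer than $\theta$ indices are in use.

Consider one such embedding. If a vertex of $K$ is mapped to $i$, we contract the $i$-th copy of $Q_C$ to a single vertex. If a block of $K$ is mapped to $j$, we contract the $j$-th copy of $Q_C$ to $Q$. Finally, we contract the fiber edges that correspond to the edges of $\Theta$. The resulting graph contains $K$. Different balls use different copies of $Q_C$, so these models are disjoint.
\end{proof}

\begin{lemma}\label{lem:sound}
Given $q$ disjoint $\cF$-models in $G_2$, we can find $\Omega(q/N)$ disjoint cycles of $G$ in polynomial time.
\end{lemma}
\begin{proof}
By \eqref{eq:J}, each model has a block that is not isomorphic to a subgraph of $J$. Since $J$ has an edge, this block is $2$-connected. If it contains a fiber edge, then it contains a cycle through that edge, and so it has more than $\lambda$ vertices by Observation~\ref{obs:fiber}. By \eqref{eq:k0}, this happens for at most $|V(G_2)|/\lambda=\Oh(Nn/\log n)=\Oh(Nk_0)$ models.

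For every other model, the block lies in a single copy of $G_1$ and has edges in two different gadgets. It contains a cycle through two such edges. The vertices of $G$ on this cycle split it into paths, each of which joins the two terminals of one gadget. Since $G$ is simple and the cycle is not contained in a gadget, there are at least three such vertices, and they form a cycle of $G$.

The cycles obtained from one copy of $G_1$ are disjoint. Let $k_1$ be their largest number over all copies. Then $q\le\Oh(Nk_0)+Nk_1$. We return the larger of the two packings, of sizes $k_0$ and $k_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By Lemmas~\ref{lem:complete} and~\ref{lem:sound}, a $\rho$-approximate solution of \fpack{} on $G_2$ yields an $\Oh(\rho)$-approximate solution of \cpack{} on $G$. Since $\log|V(G_2)|=\Oh(\log n)$, the theorem follows from Proposition~\ref{prop:fs}.
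\end{proof}

\section{Conclusion}

We have shown that the logarithmic gap in the Erd\H{o}s--P\'osa theorem is not the limit for approximating packings. Every admissible family can be packed within a factor $\Oh(\sqrt{\log h})$ in polynomial time, and the exponent $1/2$ is optimal for every family of connected minors without a tree. This complements the FPT approximation schemes of~\cite{IKKRS} by determining, up to lower-order factors, what their parameters give when the running time must be polynomial.

Two questions remain. First, our upper and lower bounds still differ by a factor $\log^\epsilon n$, and the lower bound rests on a quasi-polynomial hardness assumption. Is it NP-hard to approximate \cpack{} within $o(\sqrt{\log n})$? The reduction of Section~\ref{sec:hard} is deterministic and loses only a constant factor, so such a result for graphs of maximum degree three would carry over to all the families in Theorem~\ref{thm:hard}.

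Second, Theorem~\ref{thm:hard} also applies when every graph in $\cF$ is non-planar, but our algorithm does not, since the Erd\H{o}s--P\'osa property then fails. It would be interesting to know whether \fpack{} has a polylogarithmic approximation in that case.

\begin{thebibliography}{99}\small

\bibitem{Alon} N.~Alon. Covering a hypergraph of subgraphs. \emph{Discrete Mathematics} 257, 2002.

\bibitem{AST} N.~Alon, P.~Seymour and R.~Thomas. A separator theorem for graphs with an excluded minor and its applications. \emph{STOC}, 1990.

\bibitem{AYZ} N.~Alon, R.~Yuster and U.~Zwick. Color-coding. \emph{Journal of the ACM} 42, 1995.

\bibitem{ALS} S.~Arnborg, J.~Lagergren and D.~Seese. Easy problems for tree-decomposable graphs. \emph{Journal of Algorithms} 12, 1991.

\bibitem{BHNSS} R.~Bar-Yehuda, M.~M.~Halld\'orsson, J.~Naor, H.~Shachnai and I.~Shapira. Scheduling split intervals. \emph{SIAM Journal on Computing} 36, 2006.

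\bibitem{BST} J.~Baste, I.~Sau and D.~M.~Thilikos. Hitting minors on bounded treewidth graphs. I. General upper bounds. \emph{SIAM Journal on Discrete Mathematics} 34, 2020.

\bibitem{Bodlaender} H.~L.~Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. \emph{SIAM Journal on Computing} 25, 1996.

\bibitem{Meta} H.~L.~Bodlaender, F.~V.~Fomin, D.~Lokshtanov, E.~Penninkx, S.~Saurabh and D.~M.~Thilikos. (Meta) Kernelization. \emph{Journal of the ACM} 63, 2016.

\bibitem{CHJR} W.~Cames van Batenburg, T.~Huynh, G.~Joret and J.-F.~Raymond. A tight Erd\H{o}s--P\'osa function for planar minors. \emph{Advances in Combinatorics} 2019:2.

\bibitem{CRST} D.~Chatzidimitriou, J.-F.~Raymond, I.~Sau and D.~M.~Thilikos. An $O(\log \mathrm{OPT})$-approximation for covering and packing minor models of $\theta_r$. \emph{Algorithmica} 80, 2018.

\bibitem{CC} C.~Chekuri and J.~Chuzhoy. Large-treewidth graph decompositions and applications. \emph{STOC}, 2013.

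\bibitem{Courcelle} B.~Courcelle. The monadic second-order logic of graphs. I. Recognizable sets of finite graphs. \emph{Information and Computation} 85, 1990.

\bibitem{Demaine} E.~D.~Demaine, T.~D.~Goodrich, K.~Kloster, B.~Lavallee, Q.~C.~Liu, B.~D.~Sullivan, A.~Vakilian and A.~van der Poel. Structural rounding: Approximation algorithms for graphs near an algorithmically tractable class. \emph{ESA}, 2019.

\bibitem{EP} P.~Erd\H{o}s and L.~P\'osa. On independent circuits contained in a graph. \emph{Canadian Journal of Mathematics} 17, 1965.

\bibitem{ES} P.~Erd\H{o}s and H.~Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl. \emph{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg} 12, 1963.

\bibitem{FJW} S.~Fiorini, G.~Joret and D.~R.~Wood. Excluded forest minors and the Erd\H{o}s--P\'osa property. \emph{Combinatorics, Probability and Computing} 22, 2013.

\bibitem{FLMS} F.~V.~Fomin, D.~Lokshtanov, N.~Misra and S.~Saurabh. Planar $\mathcal F$-deletion: Approximation, kernelization and optimal FPT algorithms. \emph{FOCS}, 2012.

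\bibitem{FLS} F.~V.~Fomin, D.~Lokshtanov and S.~Saurabh. Excluded grid minors and efficient polynomial-time approximation schemes. \emph{Journal of the ACM} 65, 2018.

\bibitem{FS} Z.~Friggstad and M.~R.~Salavatipour. Approximability of packing disjoint cycles. \emph{Algorithmica} 60, 2011. Preliminary version in \emph{ISAAC}, 2007.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, second edition, 1993.

\bibitem{IKKRS} T.~Inamdar, L.~Kanesh, M.~Kundu, M.~S.~Ramanujan and S.~Saurabh. FPT approximations for packing and covering problems parameterized by elimination distance and even less. arXiv:2310.03469, 2023.

\bibitem{Kim} E.~J.~Kim, A.~Langer, C.~Paul, F.~Reidl, P.~Rossmanith, I.~Sau and S.~Sikdar. Linear kernels and single-exponential algorithms via protrusion decompositions. \emph{ACM Transactions on Algorithms} 12, 2016.

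\bibitem{Kostochka} A.~V.~Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. \emph{Combinatorica} 4, 1984.

\bibitem{KP} A.~Kostochka and L.~Pyber. Small topological complete subgraphs of ``dense'' graphs. \emph{Combinatorica} 8, 1988.

\bibitem{KNSVY} M.~Krivelevich, Z.~Nutov, M.~R.~Salavatipour, J.~Verstra\"ete and R.~Yuster. Approximation algorithms and hardness results for cycle packing problems. \emph{ACM Transactions on Algorithms} 3, 2007.

\bibitem{RS} N.~Robertson and P.~D.~Seymour. Graph minors. V. Excluding a planar graph. \emph{Journal of Combinatorial Theory, Series B} 41, 1986.

\bibitem{SV} M.~R.~Salavatipour and J.~Verstra\"ete. Disjoint cycles: Integrality gap, hardness, and approximation. \emph{IPCO}, 2005.

\bibitem{Thomassen} C.~Thomassen. On the presence of disjoint subgraphs of a specified type. \emph{Journal of Graph Theory} 12, 1988.

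\end{thebibliography}

\end{document}
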